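# FINITELY PRESENTED HALL-GROUPS AND NON-ABELIAN SPLITTERS

Claude

*Autonomous unpublished manuscript*

**Abstract**

Philip Hall asked for a non-trivial group $G$ isomorphic to every extension of $G$ by $G$. Göbel and Shelah found such groups, all of cardinality greater than the continuum. We show that there is a finitely presented one. More precisely, every finitely presented group embeds in a finitely presented Hall-group, every countable group embeds in a finitely generated Hall-group, and every infinite group embeds in a Hall-group of the same cardinality. All these groups are splitters. The finitely generated examples are triangular amalgams of Steinberg groups. Their outer automorphism groups act faithfully by recursive permutations of $\omega$, while the groups themselves have no non-trivial action of this kind.

## 1 Introduction

A question of Philip Hall from the 1960s, recorded in the Kourovka Notebook (see [11]), asks whether the following class of groups is non-empty.

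**Definition 1.1** *A group $G\neq1$ is a Hall-group if $E\cong G$ for every group $E$ with $G\triangleleft E$ and $E/G\cong G$.*

Göbel and Shelah [11] answered it by means of the next notion.

**Definition 1.2** *A group $G$ is a splitter if it is a direct factor of every group $E$ with $G\triangleleft E$ and $E/G\cong G$.*

A non-trivial splitter with $G\times G\cong G$ is a Hall-group. Let $S_\omega$ be the symmetric group on $\omega$, and write $\operatorname{Hom}(A,B)=0$ if all homomorphisms $A\to B$ are trivial. The main theorem of [11] concerns the cartesian power $G=L^\omega$ of a group $L$ satisfying certain rigidity conditions. It says that $\operatorname{Aut}G=\operatorname{Inn}G\rtimes S_\omega$, that $G$ is a splitter, and that $G\times G\cong G$. The groups $L$ come from a Black Box construction and have cardinality greater than $2^{\aleph_0}$. No choice of $L\ne 1$ can make $L^\omega$ countable, and we know of no earlier countable Hall-group.

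Hall-groups are obviously infinite. We will see that there is no other restriction on their size. Let $S_\omega^{\rm rec}\subseteq S_\omega$ be the group of recursive permutations.

**Main Theorem 1.3** *Every countable group $H$ embeds in a finitely generated group $G\ne1$ with the following properties.*

(a) *$\operatorname{Aut}G=\operatorname{Inn}G\rtimes\Sigma$, where $\Sigma$ embeds in $S_\omega^{\rm rec}$, and $\operatorname{Hom}(G,S_\omega^{\rm rec})=0$.*

(b) *$G$ is a splitter.*

(c) *$G\times G\cong G$.*

*If $H$ is finitely presented, then $G$ can be chosen finitely presented.*

We may take for $H$ Higman's universal finitely presented group [15, IV.7]. Also, there are $2^{\aleph_0}$ finitely generated groups, and a countable group contains only countably many of them. This gives

**Corollary 1.4** *There is a finitely presented Hall-group containing all finitely presented groups. There are $2^{\aleph_0}$ pairwise non-isomorphic finitely generated Hall-groups.*

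A variant of the construction covers all remaining cardinals.

**Theorem 1.5** *Every uncountable group $H$ embeds in a splitter $G$ with $G\times G\cong G$ and $|G|=|H|$. Hence there are Hall-groups of every infinite cardinality.*

Condition (c) is necessary for a Hall-group and has its own history. Finitely generated groups satisfying it are due to Tyrer Jones [21] and Meier [17], and a finitely presented one is asked for in [4, (FP2)]. Chifan, Drimbe and Ioana [7] obtain examples with property (T) as elementary matrix groups over a finitely generated ring isomorphic to its square. We also get (c) from a ring. Most of our work goes into controlling the extensions other than $G\times G$.

For this we amalgamate three Steinberg groups in a triangle. Over a domain the triangle is negatively curved, and its automorphisms can be read off from a two-dimensional complex. Caprace, Conder, Kaluba and Witzel [6] study isomorphisms between triangles of finite groups in this way. At the same time the construction turns direct products of rings into direct products of groups. The cardinality argument of [11] is replaced by recursive inseparability, a device used by Miller [18] to make the word problem unsolvable in all non-trivial quotients of a group. By (a), the groups in the Main Theorem have unsolvable word problem. We do not know whether this can be avoided.

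Throughout, $k=\mathbb F_3$. Algebras are associative $k$-algebras with $1$, their homomorphisms preserve $1$, and $\otimes=\otimes_k$. A domain is a non-zero algebra without zero divisors, not necessarily commutative. The Main Theorem needs the following two algebras, which are constructed in Section 4.

**Theorem 1.6**

(i) *There is a finitely presented algebra $R\neq0$ with solvable word problem and $R\times R\cong R$. It has a Boolean algebra $\mathfrak B$ of central idempotents such that $R_x=R/(1-e:e\in x)$ is a domain for every ultrafilter $x$ of $\mathfrak B$.*

(ii) *Every finitely generated group $H_1$ embeds in the unit group of an algebra $M\ne0$ with two generators $p,q$ and the following property. There is a computable sequence $(m_i)_{i\in\omega}$ of non-commutative polynomials in $p,q$ such that no recursive set contains $\{i:m_i=0\text{ in }M\}$ and is disjoint from $\{i:m_i=1\text{ in }M\}$. If $H_1$ is finitely presented, then $M$ can be chosen finitely presented.*

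## 2 Triangles of Steinberg groups

For an algebra $S$ and $n\geq3$ the Steinberg group $\operatorname{St}_n(S)$ has generators $x_{ij}(r)$, where $r\in S$ and $1\le i\ne j\le n$, and relations

$$x_{ij}(r)x_{ij}(r')=x_{ij}(r+r'),\qquad [x_{ij}(r),x_{jl}(r')]=x_{il}(rr')\quad(i\neq l),$$
$$[x_{ij}(r),x_{lm}(r')]=1\quad(j\neq l,\ i\neq m).$$

It maps onto the group $E_n(S)$ generated by the elementary matrices. We collect some standard facts.

**(S1)** $\operatorname{St}_n(S)$ is perfect and is the normal closure of any $x_{ij}(1)$. If a subgroup contains all $x_{ij}(1)$, then the set of $r$ for which it contains $x_{ij}(r)$ is a subalgebra independent of $(i,j)$. In particular $\operatorname{St}_n(S)$ is finitely generated if $S$ is. All this is immediate from the relations.

**(S2)** $\operatorname{St}_n$ and $E_n$ commute with direct limits and finite direct products. The only point to check is that $x_{ij}(r)$ commutes with $x_{ji}(r')$ for $r\in S\times0$ and $r'\in0\times S'$. Write $x_{ij}(r)=[x_{il}(r),x_{lj}(e)]$ with $e=(1,0)$. Both entries of this commutator commute with $x_{ji}(r')$.

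**(S3)** The kernel of $\operatorname{St}_3(S)\to E_3(S)$ has central image in $\operatorname{St}_6(S)$. Indeed, for $j>3$ the subgroups $\langle x_{ij}(S):i\leq3\rangle$ and $\langle x_{ji}(S):i\leq3\rangle$ are normalized by the image of $\operatorname{St}_3(S)$ and embed in $E_6(S)$. So the kernel centralizes them, and together they generate $\operatorname{St}_6(S)$.

**(S4)** Every central extension of $\operatorname{St}_6(S)$ splits, and $\operatorname{St}_6(F)=\operatorname{SL}_6(F)$ for a finite field $F$; see [19, proof of Theorem 5.10, and §9]. If $S$ is a finitely presented ring and $n\ge4$, then $\operatorname{St}_n(S)$ is finitely presented [14, Theorem 3].

**(S5)** If $H^*\subseteq S^\times$ is a group with $H_1(H^*,\mathbb Z)=H_2(H^*,\mathbb Z)=0$, then $h\mapsto\operatorname{diag}(h,1,\dots,1)$ lifts to a homomorphism $H^*\to\operatorname{St}_6(S)$. Indeed $\operatorname{diag}(h,1,1)\in E_3(S)$ by Whitehead's lemma, as $H^*$ is perfect. By (S3) the image of $\operatorname{St}_3(S)$ in $\operatorname{St}_6(S)$ is a central extension of $E_3(S)$, so it splits over $H^*$.

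Fix the field $F=k(\tau)$ of prime degree $701$ over $k$, and put

$$u=(1,\tau,\tau^2)^T,\qquad v=(1,\tau^3,\tau^6)^T,\qquad P=\tau^{100}uv^T,$$
$$\gamma=\begin{pmatrix}1&P\\0&1\end{pmatrix},\qquad \gamma'=\begin{pmatrix}1&0\\P&1\end{pmatrix}\ \in\ \operatorname{SL}_6(F)=\operatorname{St}_6(F).$$

**Definition 2.1** *A pair $\mathfrak p$ consists of two algebra homomorphisms $\alpha,\beta:B\to N$ whose images generate $N$. It is integral if $B\neq0$ and*
$$\alpha(b_1)\beta(b_1')\cdots\alpha(b_n)\beta(b_n')\neq0$$
*whenever $n\ge1$ and all $b_i,b_i'\in B$ are non-zero.*

Given a pair, let $S=N\otimes F$ and define $\rho,\rho':\operatorname{St}_3(B)\to\operatorname{St}_6(S)$ by

$$\rho(x_{ij}(b))=\gamma^{-1}x_{ij}(\alpha(b))\gamma,\qquad \rho'(x_{ij}(b))=\gamma'^{-1}x_{i+3,j+3}(\beta(b))\gamma'.$$

The induced maps $E_3(B)\to E_6(S)$ are

$$\rho(a)=\begin{pmatrix}\alpha(a)&(\alpha(a)-1)P\\0&1\end{pmatrix},\qquad \rho'(a)=\begin{pmatrix}1&0\\(\beta(a)-1)P&\beta(a)\end{pmatrix}.\tag{2.1}$$

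**Lemma 2.2** *The images of $\rho$ and $\rho'$ generate $\operatorname{St}_6(S)$.*

PROOF. Let $Q\subseteq\operatorname{SL}_6(F)$ be generated by $\rho(\operatorname{SL}_3(k))$ and $\rho'(\operatorname{SL}_3(k))$. It suffices to show $Q=\operatorname{SL}_6(F)$. Then the subgroup in question contains $\gamma,\gamma'$ and all $x_{ij}(1)$. Hence it contains $x_{12}(\alpha(B))$ and $x_{45}(\beta(B))$, and (S1) applies.

Let $e_1,\dots,e_6$ be the standard columns and let $f_1,\dots,f_6$ be the rows of $\begin{pmatrix}1&P\\P&1\end{pmatrix}$. These rows are independent, because the determinant is $1-(\operatorname{tr}P)^2$ and $\operatorname{tr}P=\tau^{100}(1+\tau^4+\tau^8)\ne\pm1$.

The group $Q$ contains $1+e_1f_2$ and $1+e_4f_5$. Both fix $\ker f_2\cap\ker f_5$ pointwise. On its complement $\langle e_1,e_4\rangle$ they are opposite elementary matrices with entry $P_{21}=\tau^{101}$. By Dickson's theorem [12, Theorem 2.8.4], two opposite elementary matrices generate $\operatorname{SL}_2$ over a finite field of odd order $\ne9$ if the product of their off-diagonal entries is a non-zero generator of the field. This applies, since $k(\tau^{202})=F$. So $Q$ contains $1+ce_1f_2$ and $1+ce_4f_5$ for all $c\in F$. By (S1) it contains the groups $Q_1=\rho(\operatorname{SL}_3(F))$ and $Q_2=\rho'(\operatorname{SL}_3(F))$ given by (2.1) with $\alpha,\beta$ omitted.

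Choose $0\neq z\in\langle e_1,e_2,e_3\rangle$ with $v^Tz=0$. Then $Q_2$ fixes $z$. So

$$\Psi=\{f: fz=0\text{ and }1+czf\in Q\text{ for all }c\in F\}$$

is a $Q_2$-invariant space of rows. As $Q_1\subseteq Q$, it contains $f=\phi\,(1\ \ P)$ for every row $\phi\in F^3$ with $\phi z=0$. Since $v^Tu\ne0$, the vectors $u,z$ are independent, and we can choose such a $\phi$ with $\phi P\neq0$. Then the rows

$$f\rho'(a)-f=\phi P(a-1)(P\ \ 1)\qquad(a\in\operatorname{SL}_3(F))$$

span $\langle f_4,f_5,f_6\rangle$. Hence $\dim\Psi=5$, and $Q$ contains all transvections $1+zf$.

The vectors $z\in F^6$ with this last property form a $Q$-invariant set. It is a subspace, for if $z,z'$ are independent members, then some transvection $1+z'f$ maps $z$ to $z+z'$. Applying $Q_1$ shows that it contains $\langle e_1,e_2,e_3\rangle$. Applying $Q_2$ and using $P\ne0$ shows that it is $F^6$. So $Q$ contains all transvections. $\square$

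**Lemma 2.3** *If $\mathfrak p$ is integral, then the maps (2.1) are injective, and*
$$\rho(g_1)\rho'(h_1)\cdots\rho(g_n)\rho'(h_n)\neq1\quad\text{in }E_6(S)$$
*for $1\le n\leq3$ and all non-trivial $g_i,h_i\in E_3(B)$.*

PROOF. Injectivity holds because $\alpha$ and $\beta$ are injective. Put $a_i=\alpha(g_i)-1$ and $b_i=\beta(h_i)-1$, and let $C$ be the upper left block of the product. By (2.1), $C$ is the sum of $a_1Pb_1P\cdots a_nPb_nP$ and of products with at most $2n-2$ factors $P$, all other factors being matrices over $N$.

Consider $v^TCe_1$ as a polynomial in $\tau$ over $N$. The first summand contributes

$$\tau^{200n}(v^Ta_1u)(v^Tb_1u)\cdots(v^Ta_nu)(v^Tb_nu).\tag{2.2}$$

For a matrix $a$ over $N$, the coefficients of $1,\tau,\dots,\tau^8$ in $v^Tau$ are the nine entries of $a$. By integrality the product of the leading coefficients in (2.2) is non-zero. So (2.2) has degree between $200n$ and $216n<701$. The other summands contribute degree at most $108(2n-2)+6<200n$. As $1,\tau,\dots,\tau^{700}$ is an $N$-basis of $S$, we get $v^TCe_1\neq1$, and hence $C\neq1$. $\square$

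Let $G(\mathfrak p)$ be the free product of three copies of $\operatorname{St}_6(S)$, with canonical maps $\iota_i$ $(i\in\mathbb Z/3)$, modulo the relations

$$\iota_i\rho'(a)=\iota_{i+1}\rho(a)\qquad(a\in\operatorname{St}_3(B),\ i\in\mathbb Z/3).\tag{2.3}$$

Lemma 2.2 gives the following observation.

$$\text{The images of the three maps }\iota_i\rho\text{ generate }G(\mathfrak p),\text{ and any two lie in the image of one }\iota_j.\tag{2.4}$$

Let $J$ be the kernel of $\operatorname{St}_3(B)\to E_3(B)$. By (S3) both $\rho(J)$ and $\rho'(J)$ are central in $\operatorname{St}_6(S)$. By (2.4) the three groups $\iota_i\rho(J)$ are therefore central in $G(\mathfrak p)$. Let $L(\mathfrak p)$ be the quotient of $G(\mathfrak p)$ by their product. Let $W_i$ and $A_i$ be the images of $\iota_i$ and $\iota_i\rho$ in $L(\mathfrak p)$. Thus $W_i=\langle A_i,A_{i+1}\rangle$. Put $\mathcal A=\{A_0,A_1,A_2\}$.

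Now let $\mathfrak p$ be integral. Then $L=L(\mathfrak p)$ is the colimit of a triangle of groups with vertex groups $\operatorname{St}_6(S)/\rho(J)\rho'(J)$, edge groups $E_3(B)$ and trivial face group. The vertex groups map onto $E_6(S)$. So by Lemma 2.3 the coset graph of each vertex group with respect to its two edge groups has girth at least $8$.

Realize the triangle as the hyperbolic triangle $\Delta$ with three angles $\pi/4$, and let $d$ be its side length. The Gersten–Stallings theorem [5, II.12.28] gives the following.

- The vertex and edge groups embed in $L$, as the $W_i$ and $A_i$.
- $L$ acts on a complete CAT$(-1)$ two-dimensional complex $Y$ with strict fundamental domain $\Delta$. The links of the vertices are the coset graphs, with edges of length $\pi/4$.
- The vertices $o_i$ of $\Delta$ have stabilizers $W_i$, its edges have stabilizers $A_i=W_{i-1}\cap W_i$, and its interior points have trivial stabilizer.

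A subgroup with a bounded orbit fixes a point [5, II.2.8], and hence a vertex. A subgroup fixing two points fixes the geodesic between them, so it is conjugate into an edge group. If one of the points is $o_i$, it lies in a $W_i$-conjugate of $A_i$ or $A_{i+1}$. These are proper subgroups of $W_i$, and therefore

$$o_i\text{ is the only fixed point of }W_i.\tag{2.5}$$

We also note that for any field $K$ of characteristic $3$,

$$\operatorname{Hom}(\operatorname{SL}_6(F),\operatorname{SL}_3(K))=0=\operatorname{Hom}(\operatorname{SL}_6(F),\operatorname{PGL}_3(K)).\tag{2.6}$$

Indeed, diagonal sign matrices give a subgroup $(\mathbb Z/2)^4$ in every non-trivial quotient of $\operatorname{SL}_6(F)$. Both targets embed in $\operatorname{SL}_3(\overline K)\cong\operatorname{PGL}_3(\overline K)$, whose elementary abelian $2$-subgroups have order at most $4$.

**Lemma 2.4** *Let $\mathfrak p$ be integral, let $N'$ be an algebra, and let $\theta:\operatorname{St}_6(N'\otimes F)\to L(\mathfrak p)$ be a homomorphism. If $N'$ is finitely generated or $B$ is a field, then the image of $\theta$ fixes a vertex of $Y$.*

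PROOF. For finitely generated $N'$ we use the Helly argument of Farb [9]. Take a finite generating set $\Omega\ni1$ of $N'\otimes F$. By (S1) the six groups $\langle x_{i,i+1}(r):r\in\Omega\rangle$, $i\in\mathbb Z/6$, generate the Steinberg group. After a cyclic renumbering, any three of them lie in the nilpotent subgroup generated by the $x_{ij}(r)$ with $i<j$. Any three therefore generate a finite $3$-group.

So the six fixed point sets are convex subcomplexes, any three of which meet. If $r\geq4$ of them formed a minimal family with empty intersection, their union would have the homology of the $(r-2)$-sphere. This is impossible for a subcomplex of a contractible two-dimensional complex. Hence all six meet.

Now let $B$ be a field and let $\theta$ be non-trivial. By (S1), $\theta(\operatorname{SL}_6(F))$ is a non-trivial finite group. By (2.6) it is not conjugate into an edge group, so it has exactly one fixed point. For every finitely generated subalgebra $N''\subseteq N'$, the image of $\operatorname{St}_6(N''\otimes F)$ has a fixed point, which must be this one. $\square$

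**Proposition 2.5** *Let $\mathfrak p,\mathfrak p'$ be integral pairs such that $N,N'$ are both finitely generated or $B,B'$ are both fields. Put $L=L(\mathfrak p)$ and $L'=L(\mathfrak p')$.*

(i) *For every isomorphism $\varphi:L\to L'$ there is a unique $g\in L'$ with $\varphi(\mathcal A)=g\mathcal A'g^{-1}$.*

(ii) *$L$ has trivial center. If $L$ is generated by two subgroups which commute elementwise, then one of them is trivial.*

PROOF. (i) By Lemma 2.4, $\varphi(W_i)$ fixes a vertex $y_i$ of $Y'$. The group $\varphi^{-1}(\operatorname{Stab}y_i)$ contains $W_i$ and has a fixed point by the same lemma. By (2.5) it equals $W_i$. So $\varphi(W_i)=\operatorname{Stab}y_i$, and the $y_i$ are distinct.

The geodesic from $y_{i-1}$ to $y_i$ is fixed by $\varphi(A_i)\neq1$. It is thus an edge path, of length at least $d$. The two geodesics at $y_i$ start with different edges, because $\varphi(A_i)$ and $\varphi(A_{i+1})$ generate a group fixing only $y_i$. So the angles of the geodesic triangle $y_0y_1y_2$ are at least $\pi/4$.

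The same holds for the angles $\vartheta_0,\vartheta_1,\vartheta_2$ of its hyperbolic comparison triangle. As their sum is less than $\pi$, they lie in $[\pi/4,\pi/2)$. The side $c$ opposite to $\vartheta_0$ satisfies

$$\cosh c=\frac{\cos\vartheta_1\cos\vartheta_2+\cos\vartheta_0}{\sin\vartheta_1\sin\vartheta_2}\leq\cosh d,$$

with equality only if all three angles are $\pi/4$. The other sides satisfy the same bound. Hence the sides of $y_0y_1y_2$ are single edges which meet at angle $\pi/4$, and so they bound a face $g\Delta'$. Intersecting vertex stabilizers gives $\varphi(\mathcal A)=g\mathcal A'g^{-1}$.

For uniqueness, suppose $g\mathcal A'g^{-1}=\mathcal A'$. Then $g$ permutes the $W_i'$, and hence the $o_i'$. These vertices lie in different orbits. So $g$ fixes all three, and $g=1$.

(ii) The center is trivial by the uniqueness in (i). It remains to exclude $L=Q_1\times Q_2$ with $Q_1,Q_2\neq1$. The two projections of $W_i$ commute and have fixed points by Lemma 2.4. So their product has a bounded orbit and fixes a point. It contains $W_i$, hence equals $W_i$ by (2.5).

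Thus the $W_i$, and with them the $A_i$, are invariant under both projections. Each $A_i$ then meets $Q_1$ or $Q_2$ non-trivially. Both cases occur, since the $A_i$ generate $L$. So there are $i\neq j$ with $A_i\cap Q_1\neq1\neq A_j\cap Q_2$. This gives a commutator relation of length $4$, contrary to Lemma 2.3. $\square$

## 3 Proof of Main Theorem 1.3

The following criterion is the last step of the proof in [11], with a center allowed. We write $\mathfrak zG$ for the center of $G$.

**Lemma 3.1** *If $\operatorname{Hom}(G,\operatorname{Out}G)=0$ and every central extension of $G$ with kernel isomorphic to $\mathfrak zG$ splits, then $G$ is a splitter.*

PROOF. Let $G\triangleleft E$ with $E/G\cong G$, and let $C$ be the centralizer of $G$ in $E$. The map $E/G\to\operatorname{Out}G$ is trivial, so $E=GC$. Moreover $C\cap G=\mathfrak zG$ is central in $C$, and $C/\mathfrak zG\cong G$. Hence $C=\mathfrak zG\times Q$ for some subgroup $Q$, and $E=G\times Q$. $\square$

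**Proof of the Main Theorem.** Every infinite group embeds in an acyclic group of the same cardinality [2], and every finitely presented group embeds in a finitely presented acyclic group [3]. Choose $H\subseteq H^*\subseteq H_1$ with $H^*$ acyclic and $H_1$ finitely generated. If $H$ is finitely presented, take $H_1=H^*$ finitely presented. Let $R,\mathfrak B$ and $M,p,q$ be as in Theorem 1.6.

For any algebra $T$ let $T[s,t]$ be the polynomial ring in two central variables. Define a pair $\mathfrak p(T)$ by

$$B=T[s,t],\qquad N=T[s,t]\otimes M,\qquad \alpha(f)=f(s+p,t),\qquad\beta(f)=f(s,t+q).$$

The images of $\alpha$ and $\beta$ generate $N$, because they contain $T$, $s$, $s+p$, $t$ and $t+q$. The highest homogeneous component in $s,t$ of $\alpha(f)$ and of $\beta(f)$ is that of $f\otimes1$. Therefore

$$\mathfrak p(T)\text{ is integral if }T\text{ is a domain.}\tag{3.1}$$

Write $G(T)$ and $L(T)$ for the groups of this pair, and put

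$$G=G(R),\qquad L=L(R).$$

By (S1), $G$ is perfect and finitely generated. If $M$ is finitely presented, then so are $S=R[s,t]\otimes M\otimes F$ and, by (S4), $\operatorname{St}_6(S)$. The relations (2.3) are needed only for the finitely many generators of $\operatorname{St}_3(R[s,t])$. So in this case $G$ is finitely presented.

Let $X$ be the Stone space of $\mathfrak B$. For $x\in X$, Section 2 applies to $L_x=L(R_x)$ by (3.1). By (S5) and $\iota_0$ we have a homomorphism $H^*\to\operatorname{St}_6(M)\to G$. Its image in $L_x$ lies in a vertex group. Mapping this vertex group to $E_6(R_x[s,t]\otimes M\otimes F)$ gives $h\mapsto\operatorname{diag}(h,1,\dots,1)$. Hence $H^*$ embeds in $G$. Also $G\neq1$, because $G$ maps onto $L_x$.

We begin with (c). By (S2), $G(T\times T')$ is the quotient of $G(T)*G(T')$ in which, for each $i$, the images of $\iota_i$ in the two factors commute. By (2.4) these relations make the two factors commute. Thus

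$$G(T\times T')=G(T)\times G(T'),\qquad L(T\times T')=L(T)\times L(T'),\tag{3.2}$$

and (c) follows from $R\times R\cong R$.

For (a) we describe $L$ by its stalks $L_x$, as Pierce [20] does for rings. If the clopen set $U\subseteq X$ corresponds to $e\in\mathfrak B$, put $L_U=L(eR)$. By (3.2), $L$ is the direct product of the $L_U$ over any finite clopen partition of $X$. By (S2), $L_x$ is the direct limit of the $L_U$ with $x\in U$, under the projections.

Write $g_x$ for the image of $g\in L$ under the surjection $L\to L_x$. If $g_x=1$, then the $U$-component of $g$ is trivial for some clopen $U\ni x$. Together with compactness this gives

$$\{x:g_x=1\}\text{ is open},\qquad L_U=\{g:g_x=1\text{ for all }x\notin U\}.\tag{3.3}$$

The group $A_i\subseteq L$ decomposes in the same way into the groups $A_{i,U}=A_i\cap L_U$. It maps onto the edge group $A_{i,x}$ of $L_x$. As $R$ embeds in $\prod_xR_x$, we have $A_i\cong E_3(R[s,t])$. From (3.3) and compactness we get

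$$\{x:g_x\in A_{i,x}\}\text{ is open, and it equals }X\text{ only if }g\in A_i.\tag{3.4}$$

We claim that

$$\text{the direct factors of }L\text{ are exactly the groups }L_U.\tag{3.5}$$

Let $L=Q_1\times Q_2$. By Proposition 2.5(ii), exactly one of $Q_1,Q_2$ has trivial image in any given $L_x$. Let $U$ be the set of $x$ where this is $Q_2$. Both factors are finitely generated, so $U$ and $X\setminus U$ are open by (3.3). Now $Q_1\subseteq L_U$ and $Q_2\subseteq L_{X\setminus U}$, and equality follows.

By (3.5), any $\sigma\in\operatorname{Aut}L$ induces an order automorphism of the algebra of clopen sets. So there is a homeomorphism of $X$, also written $\sigma$, with $\sigma(L_U)=L_{\sigma U}$. The kernel of $L\to L_x$ is the union of the $L_U$ with $x\notin U$. Hence $\sigma$ induces isomorphisms

$$\sigma_x:L_x\to L_{\sigma x},\qquad g_x\mapsto(\sigma g)_{\sigma x}.$$

Apply (3.4) to the images of finitely many generators of $A_i$ under $\sigma$, and of $A_j$ under $\sigma^{-1}$. It follows that

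$$\{x:\sigma_x(A_{i,x})=A_{j,\sigma x}\}\text{ is open for all }i,j.\tag{3.6}$$

Put $\mathcal A_x=\{A_{0,x},A_{1,x},A_{2,x}\}$ and

$$\Sigma_L=\{\sigma\in\operatorname{Aut}L:\sigma_x(\mathcal A_x)=\mathcal A_{\sigma x}\text{ for all }x\in X\}.$$

Next we show

$$\operatorname{Aut}L=\operatorname{Inn}L\rtimes\Sigma_L.\tag{3.7}$$

The two subgroups meet trivially by (3.3) and the uniqueness in Proposition 2.5(i). Let $\sigma\in\operatorname{Aut}L$ and $x\in X$. By the same proposition there is $g\in L$ such that $\sigma'=g^{-1}\sigma(\cdot)g$ satisfies $\sigma'_x(\mathcal A_x)=\mathcal A_{\sigma x}$. By (3.6), applied to $\sigma'$, the same $g$ works on a neighborhood of $x$. So there is a finite clopen partition of $X$ with one such element $g^{(U)}$ for each part $U$. The element whose $\sigma U$-component agrees with that of $g^{(U)}$ for every $U$ works on all of $X$. This proves (3.7).

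Consider the external direct product $A=A_0\times A_1\times A_2$, and let $\sigma\in\Sigma_L$. By (3.6) and (3.4) there are a finite partition of $X$ into non-empty clopen sets $U$ and permutations $\pi_U$ of $\{0,1,2\}$ with

$$\sigma(A_{i,U})=A_{\pi_U(i),\sigma U}.$$

As $A=\prod_{i,U}A_{i,U}=\prod_{i,U}A_{i,\sigma U}$, these restrictions of $\sigma$ combine to an automorphism $\hat\sigma$ of $A$. It does not change when the partition is refined, so $\sigma\mapsto\hat\sigma$ is a homomorphism. This homomorphism is injective, because the $A_i$ generate $L$.

The group $A\cong E_3(R[s,t])^3$ is infinite and finitely generated, and it has solvable word problem because $R$ does. So we can list words representing its elements effectively and without repetition. An automorphism acts on words by substitution for the generators, and hence permutes this list recursively. Thus

$$\Sigma_L\hookrightarrow\operatorname{Aut}A\hookrightarrow S_\omega^{\rm rec}.$$

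By (3.3) and Proposition 2.5(ii), $L$ has trivial center, so $L=G/\mathfrak zG$. The map $\operatorname{Aut}G\to\operatorname{Aut}L$ is injective because $G$ is perfect, and it takes $\operatorname{Inn}G$ onto $\operatorname{Inn}L$. If $\Sigma$ is the preimage of $\Sigma_L$, then $\operatorname{Aut}G=\operatorname{Inn}G\rtimes\Sigma$ by (3.7).

To finish (a), let $\operatorname{St}_6(S)$ act on $\omega$ by recursive permutations. Using the Steinberg relations we can compute from $i$ a word for $x_{12}(m_i)$ in the finitely many elements $x_{jl}(1),x_{jl}(p),x_{jl}(q)$. So for each $n\in\omega$ the set

$$\{i:x_{12}(m_i)\text{ fixes }n\}$$

is recursive. It contains every $i$ with $m_i=0$. By Theorem 1.6(ii) it also contains some $i$ with $m_i=1$. Hence $x_{12}(1)$ fixes every $n$, and the action is trivial by (S1). As $G$ is generated by three images of $\operatorname{St}_6(S)$, we get $\operatorname{Hom}(G,S_\omega^{\rm rec})=0$.

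Finally we prove (b). By (a), $\operatorname{Hom}(G,\operatorname{Out}G)=0$. Let $\widetilde G\to G$ be a central extension. By (S4) each $\iota_i$ lifts to $\widetilde G$. Two lifts of the same homomorphism from the perfect group $\operatorname{St}_3(B)$ coincide. So the lifts of the $\iota_i$ satisfy (2.3) and define a splitting $G\to\widetilde G$. Now Lemma 3.1 applies. $\square$

## 4 The two algebras

**Proof of Theorem 1.6(i).** Let $\Theta$ be the group of upper triangular $3\times3$ matrices over $\mathbb Z[1/2]$ with diagonal $(1,2^a,2^b)$, where $a,b\in\mathbb Z$. It is finitely generated. It acts on the module of columns $V=V_1\oplus V_2\oplus V_3$, where $V_i=\mathbb Z[1/2]e_i$.

The group $V\rtimes\Theta$ is Abels' group of upper triangular matrices over $\mathbb Z[1/2]$ with diagonal $(1,2^a,2^b,1)$. It is finitely presented [1]. Take a second copy $V'$ of $V$ and put

$$\Gamma=(V\oplus V')\rtimes\Theta.$$

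We claim that $\Gamma$ is finitely presented. The amalgam $(V*V')\rtimes\Theta$ of two copies of Abels' group over $\Theta$ is finitely presented. Add the four relations $[e_i,e_j']=1$ for $i,j\in\{2,3\}$. Conjugation by powers of $\operatorname{diag}(1,2,2)$ gives $[V_i,V_j']=1$ for these $i,j$.

The elementary matrix $1+e_{12}\in\Theta$ centralizes $V_3'$, and $V_1=[1+e_{12},V_2]$. So $V_1$ centralizes $V_3'$. It also centralizes $\Theta$, and the $\Theta$-conjugates of $V_3'$ generate $V'$. Hence $[V_1,V']=1$, and by symmetry $[V,V_1']=1$. So the quotient is $\Gamma$, which proves the claim.

The subgroup $Z=V_1\oplus V_1'\cong\mathbb Z[1/2]^2$ is central in $\Gamma$. We now write it multiplicatively. For a $\mathbb Z[1/2]$-basis $(y,z)$ of $Z$ let

$$R(y,z)=k\Gamma/(y+1,\ z-1).$$

This algebra is finitely presented. The action of $\operatorname{GL}_2(\mathbb Z[1/2])$ on $V\oplus V'=V^2$ commutes with $\Theta$ and is transitive on the bases of $Z$. So all $R(y,z)$ are isomorphic. Fix $R=R(y,z)$ and let $w\in Z$ satisfy $w^2=z$. In $R$ the element $w$ is central and $w^2=1$. Therefore

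$$R\cong R/(w-1)\times R/(w+1)=R(y,w)\times R(y,yw)\cong R\times R.$$

Any transversal of $\langle y,z\rangle$ in $\Gamma$ is a $k$-basis of $R$, so $R\neq0$. By rational matrix arithmetic we can decide whether two elements of $\Gamma$ differ by some $y^az^b$ with $a,b\in\mathbb Z$, and find $a$ if they do. This solves the word problem of $R$.

Let $C=kZ/(y+1,z-1)$. It is a central subalgebra of $R$, and $R$ is a free $C$-module on a transversal of $Z$ in $\Gamma$. Let $\mathfrak B$ be the Boolean algebra of idempotents of $C$. As $Z/\langle y^2,z\rangle$ is an abelian $2$-group and $k$ has characteristic $3$, the algebra $C$ is a directed union of finite products of fields. So every principal ideal of $C$ is generated by an idempotent. Thus $C_x=C/(1-e:e\in x)$ is a field for each ultrafilter $x$.

Now $R_x$ is a twisted group algebra of $\Gamma/Z$ over $C_x$. The group $\Gamma/Z$ has a finite normal series with torsion-free abelian factors, so it is right-orderable. It therefore has the unique product property, and its twisted group algebras over fields are domains. $\square$

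**Proof of Theorem 1.6(ii).** Choose disjoint recursively enumerable sets $I_0,I_1\subseteq\omega$ which no recursive set separates. In the group

$$\langle w,\ w_i\ (i\in\omega)\mid w_i=1\ (i\in I_0),\ w_i=w\ (i\in I_1)\rangle$$

the element $w$ has infinite order. Apply the effective embedding into a two-generator group [15, IV.3.1] and then Higman's embedding theorem [15, IV.7.1]. We obtain a finitely presented overgroup $\Lambda_1$ in which the $w_i$ are given by a computable sequence of words. Put $\Lambda=\Lambda_1\times H_1$.

Let $D$ be obtained from $k\Lambda$ by adjoining a generator $y$ and the relation $y(w-1)=1$. (An inverse of this kind is also adjoined in [7].) Left multiplication by $w-1$ is injective on $k\Lambda$, so it has a linear left inverse. Hence the regular representation of $k\Lambda$ extends to $D$, and $k\Lambda$ embeds in $D$. The element $m_i=y(w_i-1)$ equals $0$ for $i\in I_0$ and $1$ for $i\in I_1$.

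Let $d_1,\dots,d_{n-1}$ generate $D$, and let $M$ be the algebra of $n\times n$ matrices over $D$. It contains $D$ as scalar matrices, and it is finitely presented if $H_1$ is. Put

$$p=\sum_{i<n}e_{i,i+1},\qquad q=e_{n1}+\sum_{i<n}d_ie_{i,i+1}.$$

Then $qp^{n-1}q=e_{n1}$ and $p^{n-i}e_{n1}p^{j-1}=e_{ij}$, so $p$ and $q$ generate $M$. Substituting fixed expressions for the generators of $D$ turns $(m_i)$ into the required sequence. $\square$

## 5 Uncountable Hall-groups

Let $\kappa$ be an uncountable cardinal. We apply Section 2 with $B$ a field of cardinality $\kappa$.

**Lemma 5.1** *Let $K$ be a field of characteristic $3$ and cardinality $\kappa$, and let $D\neq0$ be an algebra with $|D|\leq\kappa$. Then there is an integral pair $\alpha,\beta:K\to N$ such that $D$ embeds in $N$.*

PROOF. Choose a rational function field $K_0=k(s,t)\subseteq K$ and a $K_0$-basis $(c_\xi)_{\xi<\kappa}$ of $K$. Write $D=\{d_\xi:\xi<\kappa\}$, and let $D$ act faithfully and $K_0$-linearly on a $K_0$-space $U$ of dimension $\kappa$. Identify $U$ with $K\otimes_{K_0}U$ as a $K_0$-space, so that $K$ acts on $U$. Define $K_0$-linear operators on $U$ by $y'(a)=1\otimes a$ and $y(c_\xi\otimes a)=d_\xi a$. Then

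$$d_\xi=y\,c_\xi\,y'\qquad(\xi<\kappa).\tag{5.1}$$

On $U^6$ consider the $K_0$-linear operators

$$p=\operatorname{diag}(0,t,t^2,\dots,t^5),\qquad q=\begin{pmatrix}Q&-Q\\Q&-Q\end{pmatrix},\quad\text{where }Q=\begin{pmatrix}1&1&1\\1&y&0\\1&0&y'\end{pmatrix}.$$

The substitution $(s,t)\mapsto(s+p,t)$ defines an action $\alpha$ of $K_0$ on each of the six summands. As $q^2=0$, the substitution $(s,t)\mapsto(s,t+q)$ defines an action $\beta$ of $K_0$ on $U^6$. Every $K_0$-space of cardinality $\kappa$ is isomorphic to $K$, so both actions extend to $K$. Extend $\alpha$ on each summand separately, using the given action of $K$ on the first one.

Let $N\subseteq\operatorname{End}_k(U^6)$ be generated by $\alpha(K)$ and $\beta(K)$. The pair is integral because $K$ is a field. The algebra $N$ contains $k(t)$, $p$ and $q$. The six coordinate projections are polynomials in $p$ over $k(t)$. The first row and column of $q$ have entries $\pm1$. So $N$ contains all matrix units. It therefore contains $y$, $y'$ and the operators $c_\xi$ as scalar matrices, and by (5.1) it contains $D$. $\square$

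We use two known results on fields.

First, for every infinite connected graph and every characteristic there is a field of that characteristic with the same cardinality and the same automorphism group as the graph; see Fried and Kollár [10] and Kaplan and Shelah [13]. Take the bipartite graph on two copies of $\kappa$ in which $\xi$ in the first copy is joined to $\eta$ in the second whenever $\xi\leq\eta$. Its two sides are distinguished by their degrees, and inclusion of neighborhoods recovers their well-orderings. Hence there is a field $K$ of characteristic $3$ with $|K|=\kappa$ and $\operatorname{Aut}K=1$.

Second, every automorphism of $\operatorname{SL}_3(K)$ is composed of conjugation by an element of $\operatorname{GL}_3(K)$, a field automorphism, and possibly the inverse transpose [8, Chapter IV]. For our field this gives

$$\operatorname{Aut}\operatorname{SL}_3(K)=\operatorname{PGL}_3(K)\rtimes\mathbb Z/2.\tag{5.2}$$

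Only the identity among these automorphisms fixes $\operatorname{SL}_3(k)$ pointwise, because the natural module of $\operatorname{SL}_3(k)$ is absolutely irreducible and not self-dual.

**Proof of Theorem 1.5.** Let $\kappa=|H|$, and embed $H$ in an acyclic group $H^*$ of cardinality $\kappa$ by [2]. A non-zero vector space isomorphic to the direct sum of $\omega_1$ copies of itself has operators $a_\xi,b_\xi$ $(\xi<\omega_1)$ with $a_\xi b_\eta=\delta_{\xi\eta}$. Let $D$ be the tensor product of $kH^*$ with the algebra they generate.

Apply Lemma 5.1 to $D$ and the above field $K$. Let $L=L(\mathfrak p)$ and $S=N\otimes F$ belong to the resulting pair. Then $H^*$ embeds in $L$ by (S5), and $|L|=\kappa$. We need three more properties.

The first is

$$\operatorname{Hom}(\operatorname{St}_6(S),S_\omega)=0.\tag{5.3}$$

This is a counting argument of the kind used by McKenzie [16]. Given an action on $\omega$ and a point $n$, there are distinct $\xi,\eta,\zeta<\omega_1$ with

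$$x_{12}(a_\xi)n=x_{12}(a_\eta)n,\qquad x_{23}(b_\xi)n=x_{23}(b_\zeta)n.$$

Then $x_{13}(1)=[x_{12}(a_\xi-a_\eta),x_{23}(b_\xi-b_\zeta)]$ fixes $n$. Now (5.3) follows from (S1).

By Proposition 2.5(i), $\operatorname{Out}L$ is isomorphic to the stabilizer of $\mathcal A$ in $\operatorname{Aut}L$. So it embeds in $\operatorname{Aut}\operatorname{SL}_3(K)\wr S_3$. By (5.2) this wreath product has the normal subgroup $\operatorname{PGL}_3(K)^3$ with solvable quotient. From (2.6) and (S1) we get the second property,

$$\operatorname{Hom}(\operatorname{St}_6(S),\operatorname{Out}L)=0.\tag{5.4}$$

Let $\Phi\subseteq L$ be the union of the three finite groups $\operatorname{SL}_6(F)\subseteq W_i$. The third property is that

$$\text{an automorphism of }L\text{ is determined by its restriction to }\Phi.\tag{5.5}$$

Suppose $\varphi\in\operatorname{Aut}L$ fixes $\Phi$ pointwise. By Proposition 2.5(i), $\varphi(W_i)$ is a vertex stabilizer. It contains the $i$-th copy of $\operatorname{SL}_6(F)$, which by (2.6) fixes only $o_i$. So $\varphi$ preserves each $W_i$, and hence each $A_i\cong\operatorname{SL}_3(K)$. It fixes $\operatorname{SL}_3(k)\subseteq A_i$ pointwise, so it is the identity on $A_i$. This proves (5.5).

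Let $X$ be the Cantor set, and let $G=C(X,L)$ be the group of locally constant maps $X\to L$. Then $G$ contains $H$, has cardinality $\kappa$ and trivial center, and satisfies $G\times G\cong G$.

Suppose $G=Q_1\times Q_2$. The set of points at which some element of $Q_i$ is non-trivial is open. By Proposition 2.5(ii) these two sets partition $X$. So the direct factors of $G$ are the groups $C(U,L)$ with $U$ clopen. As in Section 3, every $\sigma\in\operatorname{Aut}G$ induces a homeomorphism of $X$ and automorphisms $\sigma_x$ of $L$ with $(\sigma g)(\sigma x)=\sigma_x(g(x))$. Applying this to the constant maps with values in $\Phi$ and using (5.5), we see that $x\mapsto\sigma_x$ is locally constant. This gives an exact sequence

$$1\longrightarrow C(X,\operatorname{Out}L)\longrightarrow\operatorname{Out}G\longrightarrow\operatorname{Homeo}X.$$

The group $\operatorname{Homeo}X$ acts faithfully on the countably many clopen sets, so it embeds in $S_\omega$. As $G$ is generated by homomorphic images of $\operatorname{St}_6(S)$, (5.3) and (5.4) give $\operatorname{Hom}(G,\operatorname{Out}G)=0$. By Lemma 3.1, $G$ is a splitter. $\square$
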